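\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,amsfonts,mathtools}
\usepackage{microtype}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\AD{\mathsf{AD}}
\def\ZF{\mathsf{ZF}}
\def\ZFC{\mathsf{ZFC}}
\def\DC{\mathsf{DC}}
\def\BB{\mathrm{BB}}
\let\term\emph

\begin{document}

\title[Growth rates and jumps of invariant functions]{Martin's conjecture for growth rates and jumps of invariant functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Part 2 of Martin's conjecture predicts that any two Turing invariant functions above the identity are comparable on a cone. Assuming determinacy, we prove this for their rates of growth, with no hypothesis of uniformity, monotonicity or complexity. We deduce that every such function $f$ satisfies either $f(x)' \equiv_T f(x) \oplus x'$ or $f(x)'' \ge_T x'''$ on a cone, and that the same gap occurs at every countable level of the jump hierarchy. If $f(x)$ is always a $\Pi^0_2(x)$ singleton, we show that the jump of $f$ is exactly an iterate of the Turing jump. In particular, every invariant function between the identity and the jump is low or high on a cone.
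\end{abstract}

\maketitle

\section{Introduction}

Martin's conjecture asserts that, under the Axiom of Determinacy, the only Turing invariant functions are the constants, the identity and the iterates of the jump, up to equivalence on a cone. Part 1 says that an invariant function is constant or above the identity. Part 2 says that the functions above the identity are prewellordered, with successor given by the jump.

The published cases of the conjecture place restrictions on the function. Part 1 holds for uniformly invariant and for regressive functions \cite{ss}, for order-preserving functions \cite{ls}, and for regressive functions on the hyperarithmetic degrees \cite{lutz}. More recently, Steifer \cite{steifer} proved that countable-to-one Borel invariant functions have cofinal range. Part 2 holds for uniformly invariant functions \cite{steel} and for Borel order-preserving functions \cite{ss}. When neither uniformity nor monotonicity is assumed, the closest result to ours is the following theorem from \cite{ds}.

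\begin{theorem}[$\ZF + \DC + \AD$; Downey and Shore]
\label{thm-ds}
If $f$ is Turing invariant and $x \le_T f(x) \le_T x'$ on a cone, then either $f(x)'' \equiv_T x''$ on a cone or $f(x)'' \equiv_T x'''$ on a cone.
\end{theorem}

A result of this kind can be obtained by taking enough jumps of $f$ to make it uniformly invariant and then quoting \cite{steel}. The number of jumps required grows with the complexity of $f$, so this approach says less and less as $f$ becomes more complicated.

In this paper we prove results on part 2 which apply to all invariant functions. The first says that their growth rates are linearly ordered. We write $\BB^z$ for the busy beaver function relative to $z$ and $\le^*$ for eventual domination.

\begin{theorem}[$\ZF + \DC + \AD$]
\label{thm-compare}
Let $f, g \colon 2^\omega \to 2^\omega$ be Turing invariant. Then one of the following holds.
\begin{enumerate}
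    \item For some increasing $h \colon \omega \to \omega$, $\BB^{f(x)} \le^* \BB^{g(x)} \circ h$ on a cone.
    \item For every increasing $h \colon \omega \to \omega$, $\BB^{g(x)} \circ h \le^* \BB^{f(x)}$ on a cone.
\end{enumerate}
In particular, if $f$ and $g$ are above the identity then either $f(x)' \le_T f(x) \oplus g(x)'$ on a cone or $g(x)' \le_T g(x) \oplus f(x)'$ on a cone.
\end{theorem}

The second locates an invariant function in the jump hierarchy.

\begin{theorem}[$\ZF + \DC + \AD$]
\label{thm-gap}
Let $f$ be Turing invariant and above the identity.
\begin{enumerate}
    \item For each $\alpha$ with $1 \le \alpha < \omega_1$, either $f(x)' \le_T f(x) \oplus x^{(\alpha)}$ on a cone or $x^{(\alpha + 2)} \le_T f(x)''$ on a cone.
    \item If $f$ is below a countable iterate of the jump on a cone (for example, if $f$ is Borel), then there is a countable $\alpha \ge 1$ such that on a cone,
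    \[
    f(x)' \le_T f(x) \oplus x^{(\alpha)} \qquad\text{and}\qquad x^{(\alpha + 1)} \le_T f(x)''.
    \]
\end{enumerate}
\end{theorem}

Taking $\alpha = 1$ in (1) shows that every invariant function above the identity is either generalized low or high$_2$ over its argument. The bounds in (2) cannot be improved, since both are equivalences when $f(x) = x^{(\gamma)}$ and $\alpha = \gamma + 1$.

The third result gives the exact conclusion predicted by Martin's conjecture for the jumps of a large class of functions. The class contains all functions between the identity and the jump, and all $\alpha$-REA operators.

\begin{theorem}[$\ZF + \DC + \AD$]
\label{thm-singleton}
Let $f$ be Turing invariant and above the identity, and suppose that $f(x)$ is a $\Pi^0_2(x)$ singleton on a cone. Then there is some $\alpha < \omega_1$ such that $f(x)' \equiv_T x^{(\alpha)}$ on a cone.

In particular, if $x \le_T f(x) \le_T x'$ on a cone, then either $f(x)' \equiv_T x'$ on a cone or $f(x)' \equiv_T x''$ on a cone.
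\end{theorem}

We make three comments. First, these theorems fall short of Martin's conjecture itself. Our method sees only rates of growth, so it does not exclude an invariant function which joins $x$ with a sufficiently random real. It does exclude one which joins $x$ with a sufficiently generic real (Corollary \ref{cor-generic}).

Second, the proofs never make $f$ uniform. However badly the reductions between values of $f$ depend on $x$, replacing $x$ by an equivalent real shifts the argument of $\BB^{f(x)}$ by at most a constant. A randomly chosen threshold removes this error, and we analyze the resulting invariant by combining the Baire property with a spectral gap. The use of expansion to study a function at the points $t \oplus r$, with $r$ random, also appears in \cite{steifer}; see \cite{thomas} for earlier connections between Martin's conjecture and strong ergodicity. Our use of the Baire property was suggested by Shelah's work on Suslin ccc forcing \cite{shelah} and by the role of Fubini's theorem in \cite{fz}.

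Third, as in \cite{lutz}, the proof appears to use more than Borel determinacy even for Borel functions. In section \ref{section-borel} we show that the Borel cases are theorems of $\ZFC$. We also show there that the Borel invariant functions above the identity are prewellordered by their arithmetic rates of growth.

\section{Preliminaries}

In this section we fix notation and collect the standard facts that we need. Until section \ref{section-borel} we work in $\ZF + \DC + \AD$.

\subsection{Background on Martin's Conjecture}

A function $f \colon 2^\omega \to 2^\omega$ is \term{Turing invariant} if $x \equiv_T y$ implies $f(x) \equiv_T f(y)$. A \term{cone} is a set of the form $\{x \mid x \ge_T z\}$, and a set is \term{cofinal} if it meets every cone. We say that $f$ is \term{above the identity} if $x \le_T f(x)$ on a cone. A countable intersection of cones contains a cone. Any fixed real is computable from every $x$ in some cone, and we will often use this without comment.

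For $u, v \in \omega^\omega$ we write $u \le^* v$, and say that $v$ \term{dominates} $u$, if $u(k) \le v(k)$ for all but finitely many $k$. The relation $=^*$ is defined similarly. ``Increasing'' means strictly increasing. We write $\mu$ for the uniform measure on $2^\omega$.

\subsection{Busy Beaver Functions and Domination}

Fix an optimal universal oracle machine whose programs are binary strings. Optimality means that for any computable family of oracle procedures indexed by strings, there is a constant $c$ such that the procedure with index $p$ has a program of length at most $|p| + c$. Let $\BB^z(k)$ be the largest output of a program of length at most $k$ which halts with oracle $z$ and input $0$ (or $0$ if there is no such program).

\begin{lemma}
\label{lemma-bb}
The function $\BB^z$ is nondecreasing, is computable from $z'$ and dominates every $z$-computable function. Moreover:
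\begin{enumerate}
    \item For each Turing functional $\Theta$ there is a constant $c$ such that if $z = \Theta(w)$ then $\BB^z(k) \le \BB^w(k + c)$ for all $k$.
    \item There is a constant $c_0$, independent of $z$, such that if $\Phi_e^z(e)$ halts then it does so within $\BB^z(e + c_0)$ steps. Thus $\BB^z \le^* u$ implies $z' \le_T z \oplus u$.
\end{enumerate}
\end{lemma}

All of this follows directly from optimality. We also need one direction of Martin's characterization of the high degrees \cite{martin66}, in relativized form.

\begin{lemma}
\label{lemma-high}
If $z \le_T w$ and $w$ computes a function dominating every $z$-computable function, then $z'' \le_T w'$.
\end{lemma}

A real $y \in 2^\omega$ is a \term{$\Pi^0_2(x)$ singleton} if $\{y\}$ is a $\Pi^0_2(x)$ class. Every $y \le_T x'$ is one: if $(y_s)$ is an $x$-computable approximation to $y$, then $y$ is the only real which agrees with $y_s$ at each position for infinitely many $s$.

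\begin{lemma}
\label{lemma-modulus}
If $y$ is a $\Pi^0_2(x)$ singleton, then there is a function $v \le_T x \oplus y$ such that $v \le^* u$ implies $y \le_T x \oplus u$.
\end{lemma}

\begin{proof}
Write the definition of $y$ as $\forall n\, \exists s\, R(n, y {\restriction} s)$, where $R$ is computable from $x$, and let $v(n)$ be the least witness $s$. After a finite change to $u$, we have $v \le u$ everywhere. Bounding $s$ by $u(n)$ gives a $\Pi^0_1(x \oplus u)$ subset of $2^\omega$ whose only element is $y$.
\end{proof}

\subsection{Jump Hierarchies}

Let $a$ be a real coding a well-order $<_a$ of type $\alpha$ on a subset of $\omega$. For $i$ in its field, define by recursion
\[
z_i(x) = \{i\} \oplus a \oplus x \oplus \{\langle j, e\rangle \mid j <_a i \text{ and } e \in H^x_j\}, \qquad H^x_i = z_i(x)'.
\]
We take $x^{(\alpha)}$ to be the join of $a$, $x$ and all the $H^x_i$. For $x \ge_T a$, this real has the usual degree and is a $\Pi^0_2(x)$ singleton, and $z_i(x) \equiv_T x^{(\beta)}$ where $\beta$ is the rank of $i$. Every Borel function is below some $x^{(\alpha)}$ on a cone. See \cite{sacks} for background.

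We say that $J \colon 2^\omega \to 2^\omega$ is \term{uniformly order-preserving} if from a program computing $y$ from $x$ one can effectively find a program computing $J(y)$ from $J(x)$.

\begin{lemma}
\label{lemma-hierarchy}
From a program computing $y$ from $x$, one can effectively find a single functional $\Theta$ such that $\Theta(z_i(x)) = z_i(y)$ for all $i$. Also, $x \mapsto x^{(\alpha)}$ is uniformly order-preserving.
\end{lemma}

\begin{proof}
An index for $\Theta$ gives a many-one reduction of $\Theta(z)'$ to $z'$ which works whenever $\Theta(z)$ is total. By the recursion theorem, we may have $\Theta$ use this reduction to read $H^y_j$ from $H^x_j$. Induction along $<_a$ shows that this is correct. The same reduction computes $y^{(\alpha)}$ from $x^{(\alpha)}$.
\end{proof}

\subsection{Determinacy Lemmas}

Under $\AD$, every set of reals is measurable and has the Baire property, and every cofinal Turing invariant set contains a cone \cite{martin68}. A perfect tree $T$ is \term{pointed} if all its paths compute $T$, in which case its set of paths $[T]$ is cofinal. The next lemma is also due to Martin; see \cite[Lemma 3.5]{mss}.

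\begin{lemma}
\label{lemma-pointed}
If a cone is partitioned into countably many pieces, then one of the pieces contains $[T]$ for some pointed perfect tree $T$.
\end{lemma}

We use the Baire property through the following theorem of Jalali-Naini and Talagrand; see \cite[Section 4.1]{bj}.

\begin{lemma}
\label{lemma-ideal}
Suppose $\mathcal I$ is a proper ideal on $\omega$ which contains the finite sets and has the Baire property. Then $\omega$ can be partitioned into finite intervals $I_0 < I_1 < \cdots$ so that no member of $\mathcal I$ includes infinitely many of them.
\end{lemma}

The next lemma lets us enter many cones at once. Its proof is the standard unfolded version of Harrington's covering game.

\begin{lemma}
\label{lemma-cones}
Suppose $(X_r)_{r \in 2^\omega}$ is a family of subsets of $2^\omega$ and $X_r$ contains a cone for almost every $r$. Then there is a real $t$ such that $\mu\{r \mid t \oplus r \in X_r\} > 0$.
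\end{lemma}

\begin{proof}
Let $R$ be the set of pairs $(r, z)$ such that $X_r$ contains the cone above $z$. Consider the following game. In round $n$, player I plays bits $r(n)$ and $z(n)$, and player II responds with a clopen set $O_n$ of measure at most $16^{-(n+1)}$. Player I wins if $(r, z) \in R$ and $r \notin \bigcup_n O_n$.

If II had a winning strategy, the union of all its responses would cover the domain of $R$. But that union has measure at most $\sum_n 4^{n+1} 16^{-(n+1)} < 1$. So I has a winning strategy. The pairs produced by this strategy form an analytic subset of $R$. Its domain is not null, since every null set is covered by some legal sequence of moves for II.

By the Jankov--von Neumann theorem and Lusin's theorem \cite{kechris}, there are a compact set $K$ of positive measure and a continuous map $r \mapsto z_r$ on $K$ with $(r, z_r) \in R$. If $t$ codes this map, then $z_r \le_T t \oplus r$, and hence $t \oplus r \in X_r$, for all $r \in K$.
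\end{proof}

\subsection{An Ergodicity Lemma}

Let $F_2$ be the free group on generators $\gamma_0, \gamma_1$, and computably identify $2^\omega$ with $2^{F_2}$. The shift action of $F_2$ then preserves both $\mu$ and Turing degrees. Its representation on the mean zero functions in $L^2(\mu)$ is a multiple of the regular representation. Since $F_2$ is not amenable, there is a constant $\kappa$ such that for every measurable $A$,
\begin{equation}
\label{eq-gap}
\mu(A)(1 - \mu(A)) \le \kappa\big(\mu(A \mathbin{\triangle} \gamma_0^{-1}A) + \mu(A \mathbin{\triangle} \gamma_1^{-1}A)\big).
\end{equation}
The following consequence is well known; see \cite{js} and \cite[Appendix A]{hk}.

\begin{lemma}
\label{lemma-ergodic}
Suppose $G \colon 2^\omega \to \omega^\omega$ is measurable and $G(\gamma_0 r) =^* G(r) =^* G(\gamma_1 r)$ for almost every $r$. Then there is some $v \in \omega^\omega$ such that $G(r) =^* v$ for almost every $r$.
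\end{lemma}

\begin{proof}
Choose $n$ so that $G(r)$, $G(\gamma_0 r)$ and $G(\gamma_1 r)$ agree on $[n, \infty)$, except for $r$ in a set of measure less than $1/(8\kappa)$. By \eqref{eq-gap}, no event determined by $G(r) {\restriction} [n, \infty)$ has measure $1/2$. So the distribution of $G(r) {\restriction} [n, \infty)$ has an atom, and $\{r \mid G(r) =^* v\}$ has positive measure for some $v$. This set is invariant modulo null sets, so it has measure one by \eqref{eq-gap}.
\end{proof}

\section{Proof of the Main Theorems}

The argument has four steps.
\begin{itemize}
    \item First, we consider sequences of integers which depend on $x$ and on a random parameter. We show that if such a sequence is almost surely invariant up to finite changes, then on a cone it is dominated by one fixed function.
    \item Next, we show that the places at which one invariant growth rate catches up with another can be recorded by such a sequence. So if there are infinitely many of them, the gaps between them are bounded by a fixed function. This gives Theorem \ref{thm-compare}.
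    \item Third, we show that on a pointed perfect tree, a function computed from a jump is dominated by an invariant growth rate. This lets us apply the second step to functions which are not themselves invariant.
    \item Finally, we translate the resulting facts about domination into facts about Turing degrees.
\end{itemize}

\subsection{Bounding almost invariant sequences}

In what follows, $\theta$ ranges over the interval $(1/8, 1/4)$, equipped with Lebesgue measure.

\begin{lemma}
\label{lemma-bound}
Suppose $u$ assigns a sequence $u_{x, \theta} \in \omega^\omega$ to each $x$ and $\theta$, and suppose that whenever $x \equiv_T y$, we have $u_{x, \theta} =^* u_{y, \theta}$ for almost every $\theta$. Then there is some $h \in \omega^\omega$ such that for all $x$ in some cone, $u_{x, \theta} \le^* h$ for almost every $\theta$.
\end{lemma}

\begin{proof}
Call a set $B \subseteq \omega$ \term{small} if there is some $h \in \omega^\omega$ such that for all $x$ in some cone, for almost every $\theta$ and for all but finitely many $n$,
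\[
u_{x, \theta}(n) \in B \implies u_{x, \theta}(n) \le h(n).
\]
The small sets form an ideal containing the finite sets. We need to show that $\omega$ is small. Suppose it is not, and let $I_0 < I_1 < \cdots$ be the intervals given by Lemma \ref{lemma-ideal}.

View a real $r$ as a sequence of columns $r_0, r_1, \ldots$ and define
\[
A_r(n) = \bigcup\, \{I_i \mid r_i \text{ begins with $n$ zeros}\}.
\]
Say that $r$ \term{catches} $v \in \omega^\omega$ if $v(n) \in A_r(n)$ for infinitely many $n$. This depends only on the $=^*$ class of $v$. Any given number belongs to $A_r(n)$ with probability $2^{-n}$, so by the Borel--Cantelli lemma,
\begin{equation}
\label{eq-catch}
\text{for each $v$, almost no $r$ catches $v$.}
\end{equation}
Let $X_r$ be the set of $x$ such that $r$ catches $u_{x, \theta}$ for a set of $\theta$ of positive measure. By our hypothesis on $u$, each $X_r$ is Turing invariant.

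We claim that $X_r$ contains a cone for almost every $r$. For almost every $r$, there are indices $i_0 < i_1 < \cdots$ such that $r_{i_k}$ begins with $k$ zeros. Set $B = \bigcup_k I_{i_k}$ and $h(n) = \max I_{i_n}$. Then every element of $B$ larger than $h(n)$ is in $A_r(n)$. So if $X_r$ were disjoint from a cone, $h$ would witness that $B$ is small, contrary to the choice of the intervals. Thus $X_r$ is cofinal, and the claim follows.

By Lemma \ref{lemma-cones}, there is a real $t$ such that
\begin{equation}
\label{eq-positive}
\mu\{r \mid t \oplus r \in X_r\} > 0.
\end{equation}
On the other hand, $t \oplus \gamma r \equiv_T t \oplus r$ for all $r$ and all $\gamma \in F_2$. By Fubini's theorem, for almost every $\theta$ the map $r \mapsto u_{t \oplus r, \theta}$ satisfies the hypothesis of Lemma \ref{lemma-ergodic}. So it is almost everywhere constant modulo $=^*$. By \eqref{eq-catch}, for almost every $\theta$, almost no $r$ catches $u_{t \oplus r, \theta}$. A second application of Fubini's theorem shows that $t \oplus r \notin X_r$ for almost every $r$, contradicting \eqref{eq-positive}.
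\end{proof}

\subsection{Comparing growth rates}

We now isolate the kind of invariance enjoyed by busy beaver functions.

\begin{definition}
A \term{rate} is a map $x \mapsto p_x$, where each $p_x \in \omega^\omega$ is nondecreasing and unbounded, such that whenever $x \equiv_T y$ there is a constant $c$ with
\[
p_x(k) \le p_y(k + c) \quad\text{for all } k.
\]
A sequence of rates $(p^i)_{i \in \omega}$ is \term{uniform} if for each pair $x \equiv_T y$, one constant works for every $i$.

We write $p \preceq q$ if for some increasing $h$, $p_x \le^* q_x \circ h$ on a cone. We write $p \ll q$ if for every increasing $h$, $p_x \circ h \le^* q_x$ on a cone.
\end{definition}

The constant may depend on $x$ and $y$ in an arbitrary way. Thus $x \mapsto \BB^{f(x)}$ is a rate for every Turing invariant $f$, by Lemma \ref{lemma-bb}. If $p$ is a rate and $h$ is increasing then $x \mapsto p_x \circ h$ is also a rate, because $h(k) + c \le h(k + c)$.

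We state the next lemma for a sequence of rates because we will need this at limit levels of the jump hierarchy.

\begin{lemma}
\label{lemma-catchup}
Let $(p^i)$ be a uniform sequence of rates and let $q$ be a rate. Suppose that for all $x$ in some cone and all $i$, there are infinitely many $k$ with $p^i_x(k) \le q_x(k)$. Then there is an increasing $h$ such that on a cone, $p^k_x(k) \le q_x(h(k))$ for all but finitely many $k$.
\end{lemma}

\begin{proof}
Define
\[
d^i_x(k) = k + \min\{l \mid p^i_x(k) \le q_x(l)\}, \qquad m^i_x(n) = |\{k \mid d^i_x(k) < n\}|.
\]
Since $d^i_x$ is increasing, $k < m^i_x(n)$ if and only if $d^i_x(k) < n$.

Suppose $x \equiv_T y$, and let $c$ be a constant which works in both directions for $q$ and for all the $p^i$. If $p^i_x(k + c) \le q_x(l)$ then $p^i_y(k) \le q_y(l + c)$. Hence $d^i_y(k) \le d^i_x(k + c)$, and so $m^i_y(n) \ge m^i_x(n) - c$. By symmetry, $|m^i_x(n) - m^i_y(n)| \le c$. Therefore, setting $s_x(i, j) = 2^{-j} m^i_x(2^j)$, we have
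\begin{equation}
\label{eq-summable}
\sum_{j} \sum_{i \le j} |s_x(i, j) - s_y(i, j)| \le c \sum_j (j + 1) 2^{-j} < \infty.
\end{equation}

Now suppose that $k \ge 1$ and $p^i_x(k) \le q_x(k)$, so that $d^i_x(k) \le 2k$. If $j$ satisfies $2k < 2^j \le 4k$, then $m^i_x(2^j) > k$ and hence $s_x(i, j) > 1/4$. So for $x$ in the given cone and for each $i$, we have $s_x(i, j) > 1/4$ for infinitely many $j$. For such $x$ and for $\theta \in (1/8, 1/4)$, let
\[
u_{x, \theta}(i) = \min\{j \ge i + 3 \mid s_x(i, j) > \theta\}.
\]
Outside the cone, let $u_{x, \theta}$ be identically $0$.

If $x \equiv_T y$, then by \eqref{eq-summable} and the Borel--Cantelli lemma, almost every $\theta$ lies between $s_x(i, j)$ and $s_y(i, j)$ for only finitely many pairs $i \le j$. For these $\theta$ we have $u_{x, \theta} =^* u_{y, \theta}$. So Lemma \ref{lemma-bound} applies, and gives a bound $h_0$, which we may take to be increasing.

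For $x$ in a sufficiently high cone, fix $\theta$ such that $u_{x, \theta} \le^* h_0$. For all large $i$, the number $j = u_{x, \theta}(i)$ satisfies $j \le h_0(i)$ and
\[
m^i_x(2^j) > 2^{j - 3} \ge 2^i > i.
\]
Thus $d^i_x(i) < 2^j$, which implies $p^i_x(i) \le q_x(2^{h_0(i)})$.
\end{proof}

\begin{lemma}
\label{lemma-compare}
For any rates $p$ and $q$, either $p \preceq q$ or $q \ll p$.
\end{lemma}

\begin{proof}
Suppose $q \ll p$ fails. Then there are an increasing $h$ and a cofinal set of $x$ for which $p_x(k) < q_x(h(k))$ infinitely often. Let $y$ be Turing equivalent to such an $x$, and let $c$ be a constant which works for $p$ and $q$ in both directions. For infinitely many $k \ge 3c$,
\[
p_y(k - c) \le p_x(k) < q_x(h(k)) \le q_y(h(k + c)) \le q_y(h(2(k - c))).
\]
The set of such $y$ is cofinal and Turing invariant, so it contains a cone. Now apply Lemma \ref{lemma-catchup} to the constant sequence $p^i = p$ and the rate whose value at $y$ is $k \mapsto q_y(h(2k))$. This gives $p \preceq q$.
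\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-compare}]
The dichotomy is Lemma \ref{lemma-compare}, applied to $\BB^{f(x)}$ and $\BB^{g(x)}$. Suppose $f$ and $g$ are above the identity. In case (1), $\BB^{g(x)} \circ h$ is computable from $g(x)'$ on a cone, so $f(x)' \le_T f(x) \oplus g(x)'$ by Lemma \ref{lemma-bb}. In case (2), take $h$ to be the identity and argue in the same way.
\end{proof}

\subsection{Replacing a function with an invariant majorant}

A particular function computed from $x'$ need not depend on $x$ in any invariant way. We will get around this by taking a maximum over all nearby presentations of $x$. The issue is to do so without using an extra jump.

\begin{lemma}
\label{lemma-majorant}
Suppose $J$ satisfies one of the following conditions.
\begin{enumerate}[(a)]
    \item $J(x) = (x \oplus g(x))'$, where $g$ is Turing invariant and $g(x)$ is a $\Pi^0_2(x)$ singleton on a cone.
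    \item $J$ is uniformly order-preserving and $x'' \le_T J(x)$ on a cone.
\end{enumerate}
Let $q$ be a rate. Then either $q_x$ is dominated by a $J(x)$-computable function on a cone, or $q_x$ dominates every $J(x)$-computable function on a cone.
\end{lemma}

Note that the lemma applies to $x^{(\alpha)}$ for every countable $\alpha \ge 1$, by (a) if $\alpha = 1$ and by (b) otherwise. It also applies to the hyperjump.

\begin{proof}
Both alternatives describe Turing invariant properties of $x$. Suppose the second fails. Then for each $x$ in some cone there is a functional $\Psi$ such that $\Psi(J(x))$ is a total function which exceeds $q_x$ infinitely often. By Lemma \ref{lemma-pointed}, a single $\Psi$ works on some pointed perfect tree $T$. In case (a), we may also assume that a single $\Pi^0_2$ formula $\varphi(x, \cdot)$ defines $g(x)$ for all $x \in [T]$.

It is enough to find a rate $p$ such that
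\begin{enumerate}[(i)]
    \item $\Psi(J(x)) \le^* p_x$ for all $x \in [T]$, and
    \item $p_x$ is dominated by a $J(x)$-computable function on a cone.
\end{enumerate}
Indeed, (i) shows that $p \ll q$ fails, so $q \preceq p$ by Lemma \ref{lemma-compare}. Then (ii) gives the first alternative.

\medskip\noindent\textbf{Case (b).} Let $p_x(k)$ be the maximum of $k$ and all the numbers $\Psi(J(y))(n)$, where $n \le k$ and $y$ is an element of $[T]$ computed from $x$ by a program of length at most $k$. By optimality of the universal machine, $p$ is a rate. Taking $y = x$ gives (i). If $x \ge_T T$, then $x''$ can decide which programs compute elements of $[T]$ from $x$. Since $J$ is uniformly order-preserving, $p_x \le_T J(x)$ on a cone.

\medskip\noindent\textbf{Case (a).} Let
\[
P = \{x \oplus g(x) \mid x \in [T]\} = \{x \oplus y \mid x \in [T] \text{ and } \varphi(x, y)\}.
\]
Then $P$ is $\Pi^0_2(T)$, and $\Psi(w')$ is total for every $w \in P$. Let $p_x(k)$ be the maximum of $k$ and all the numbers $\Psi(w')(n)$, where $n \le k$ and $w$ is an element of $P$ computed from $x \oplus g(x)$ by a program of length at most $k$. Since $g$ is Turing invariant, $p$ is a rate. Taking $w = x \oplus g(x)$ gives (i).

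For (ii), let $x \ge_T T$ and put $z = x \oplus g(x)$. Given a program $e$ and a number $n$, let $w$ be the possibly partial sequence which $e$ computes from $z$. Using $z'$, carry out the following two searches in parallel.
\begin{itemize}
    \item Look for a witness that $w$ is not a total element of $P$. This statement is $\Sigma^0_2(z)$, so $z'$ finds a witness exactly when it is true.
    \item Run $\Psi$ on input $n$ with the oracle $\{i \mid \Phi_i^w(i) \text{ halts}\}$. This set is c.e.\ in $z$ uniformly in $e$, even if $w$ is partial.
\end{itemize}
If $w \notin P$ then the first search halts. If $w \in P$ then only the second halts, and it returns $\Psi(w')(n)$. So $z'$ computes a total function of $e$ and $n$ which equals $\Psi(w')(n)$ whenever $w \in P$. Taking maxima gives a $z'$-computable bound on $p_x$.
\end{proof}

\subsection{Locating $f$ in the jump hierarchy}

Fix a Turing invariant function $f$ above the identity, and let $q_x = \BB^{f(x)}$. Define the \term{level} of $f$ to be the least countable $\alpha \ge 1$, if there is one, such that $q_x$ is dominated by an $x^{(\alpha)}$-computable function on a cone. If $f(x) \le_T x^{(\gamma)}$ on a cone, then the level exists and is at most $\gamma + 1$.

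\begin{lemma}
\label{lemma-level}
Let $1 \le \alpha < \omega_1$. Each of the following conclusions holds on a cone.
\begin{enumerate}
    \item If the level of $f$ is at most $\alpha$, then $f(x)' \le_T f(x) \oplus x^{(\alpha)}$.
    \item If the level of $f$ is greater than $\alpha$ or does not exist, then $x^{(\alpha)} \le_T f(x)'$ and $x^{(\alpha + 2)} \le_T f(x)''$.
    \item If the level of $f$ is $\alpha$, and $\alpha$ is $1$ or a limit ordinal, then $x^{(\alpha)} \le_T f(x)'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{lemma-bb}. In part (2), Lemma \ref{lemma-majorant} shows that on a cone, $q_x$ dominates every $x^{(\alpha)}$-computable function. By Lemma \ref{lemma-modulus}, $x^{(\alpha)} \le_T x \oplus q_x \le_T f(x)'$. Lemma \ref{lemma-high} then gives $x^{(\alpha + 2)} \le_T f(x)''$.

Part (3) is clear if $\alpha = 1$, so suppose $\alpha$ is a limit. Part (2) shows that $f(x)'$ computes each earlier jump, and we need to make this uniform. Fix a presentation of $\alpha$ with field $\omega$ and set
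\[
p^i_x(k) = \max_{j \le i} \BB^{z_j(x)}(k),
\]
where $\le$ is the usual order on $\omega$. By Lemmas \ref{lemma-bb} and \ref{lemma-hierarchy}, this is a uniform sequence of rates. Each $p^i_x$ is computable from $x^{(\beta)}$ for some $\beta < \alpha$. So by Lemma \ref{lemma-majorant} and the minimality of $\alpha$, there is a cone on which $p^i_x \le^* q_x$ for every $i$. Let $h$ be given by Lemma \ref{lemma-catchup}. For $x$ in a sufficiently high cone, some finite modification $v$ of $q_x \circ h$ is computable from $f(x)'$ and satisfies
\[
\BB^{z_i(x)}(k) \le v(k) \quad\text{whenever } i \le k.
\]

We can now compute the whole hierarchy from $x \oplus v$. To decide whether $e \in H^x_i$, run $\Phi_e^{z_i(x)}(e)$ for $v(\max(i, e + c_0))$ steps, answering queries about earlier columns by recursive calls. By Lemma \ref{lemma-bb} and induction along the well-order, this procedure halts with the correct answer.
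\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gap}]
Part (1) follows from the first two parts of Lemma \ref{lemma-level}. For part (2), let $\alpha$ be the level of $f$, so that $f(x)' \le_T f(x) \oplus x^{(\alpha)}$ on a cone. If $\alpha$ is $1$ or a limit, then $x^{(\alpha)} \le_T f(x)'$ and hence $x^{(\alpha + 1)} \le_T f(x)''$ on a cone. Otherwise $\alpha = \beta + 1$ with $\beta \ge 1$, and Lemma \ref{lemma-level}(2), applied to $\beta$, gives the same conclusion.
\end{proof}

To prove Theorem \ref{thm-singleton}, we apply Lemma \ref{lemma-majorant} a second time with the roles of $f$ and the jump hierarchy exchanged.

\begin{proof}[Proof of Theorem \ref{thm-singleton}]
By Lemma \ref{lemma-pointed}, a single $\Pi^0_2$ formula defines $f$ on some pointed perfect tree. The restriction of $f$ to this tree has a Borel graph and so is Borel. Thus there is a countable $\gamma$ such that $f(x) \le_T x^{(\gamma)}$ cofinally, and hence on a cone. So $f$ has a level $\alpha$. For the rest of the proof we work on a sufficiently high cone.

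Every $f(x)$-computable function is dominated by $q_x$, and hence by an $x^{(\alpha)}$-computable function. By Lemma \ref{lemma-modulus}, $f(x) \le_T x^{(\alpha)}$. Lemma \ref{lemma-level}(1) then gives $f(x)' \le_T x^{(\alpha)}$. If $\alpha$ is $1$ or a limit, we are done by Lemma \ref{lemma-level}(3).

So suppose $\alpha = \beta + 1$ with $\beta \ge 1$. By Lemma \ref{lemma-level}(2),
\[
x^{(\beta)} \le_T f(x)' \le_T x^{(\beta + 1)} \qquad\text{and}\qquad x^{(\beta + 2)} \le_T f(x)''.
\]
Apply Lemma \ref{lemma-majorant}(a) with $g = f$ to the rate $x \mapsto \BB^{x^{(\beta)}}$. If $\BB^{x^{(\beta)}}$ dominated every $f(x)'$-computable function, then Lemma \ref{lemma-high}, with $z = f(x)'$ and $w = x^{(\beta + 1)}$, would give
\[
f(x)''' \le_T x^{(\beta + 2)} \le_T f(x)'',
\]
which is impossible. So $\BB^{x^{(\beta)}}$ is dominated by an $f(x)'$-computable function. Since $x^{(\beta)} \le_T f(x)'$, Lemma \ref{lemma-bb} gives $x^{(\beta + 1)} \le_T f(x)'$, as required.

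Finally, if $x \le_T f(x) \le_T x'$ then $f(x)$ is a $\Pi^0_2(x)$ singleton, and $\alpha$ must be $1$ or $2$.
\end{proof}

\subsection{Generic reals and hyperarithmetic domination}

We record two more consequences of Lemma \ref{lemma-compare}. Recall that a real is \term{weakly 2-generic} relative to $x$ if it meets every dense set of strings which is c.e.\ in $x'$.

\begin{corollary}
\label{cor-generic}
There is no Turing invariant $f$ such that for cofinally many $x$, $f(x) \equiv_T x \oplus G$ for some $G$ which is weakly 2-generic relative to $x$.
\end{corollary}

\begin{proof}
Suppose there is, and let $p_x = \BB^x$ and $q_x = \BB^{f(x)}$. The lengths of the blocks of zeros in $G$ give a $G$-computable function which no $x'$-computable function dominates. So $q \preceq p$ fails, and hence $p \ll q$.

Given a string $\sigma$ of length $k$, go through the programs of length at most $k$ in order. For each one, if some extension of the current string makes it halt (with $x$ as the other half of the oracle), pass to the first such extension found. Call the result $\sigma^*$. The map $\sigma \mapsto \sigma^*$ is computable from $x'$, so $G$ extends $\sigma^*$ for arbitrarily long $\sigma$. When it does, $x$ can compute $\BB^{x \oplus G}(k) + 1$ from $\sigma$ together with fewer than $2^{k+1}$ bits recording which searches succeeded. Thus $\BB^{x \oplus G}(k) < \BB^x(2^{k+2})$ for infinitely many $k$. It follows that $q_x(k) < p_x(4^k)$ for infinitely many $k$, contradicting $p \ll q$.
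\end{proof}

\begin{corollary}
Let $f$ and $g$ be Turing invariant and above the identity. On a cone, either every function hyperarithmetic in $f(x)$ is dominated by one hyperarithmetic in $g(x)$, or a single function hyperarithmetic in $f(x)$ dominates all those hyperarithmetic in $g(x)$.
\end{corollary}

\begin{proof}
Suppose both alternatives fail on a cone. For $x$ in this cone, let $F(x) = f(x)^{(\xi)}$, where $\xi < \omega_1^{f(x)}$ is least such that no function hyperarithmetic in $g(x)$ dominates $\BB^{f(x)^{(\xi)}}$. Let $G(x) = g(x)^{(\eta)}$, where $\eta < \omega_1^{g(x)}$ is least such that $\BB^{F(x)}$ fails to dominate some $g(x)^{(\eta)}$-computable function. In both cases, use the presentation of least index.

The ordinals $\xi$ and $\eta$ depend only on the degree of $x$, so $F$ and $G$ are Turing invariant by Spector's uniqueness theorem \cite{sacks}. Since $\BB^{G(x)}$ exceeds $\BB^{F(x)}$ infinitely often, Lemma \ref{lemma-compare} gives an increasing $h$ such that $\BB^{F(x)} \le^* \BB^{G(x)} \circ h$ on a cone. For $x \ge_T h$, this contradicts the choice of $\xi$.
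\end{proof}

\section{The Case of Borel Functions}
\label{section-borel}

In this section we remove the determinacy hypothesis for Borel functions. The cone theorem and Lemma \ref{lemma-pointed} hold in $\ZFC$ for Borel sets and Borel partitions, by Borel determinacy. The difficulty is Lemma \ref{lemma-bound}: even if $u$ is Borel, the definition of the ideal of small sets is $\mathbf{\Sigma^1_2}$, and $\ZFC$ does not prove that all such sets have the Baire property. However, the conclusion of the lemma is absolute.

\begin{lemma}[$\ZFC$]
\label{lemma-borelbound}
Lemma \ref{lemma-bound} holds for Borel $u$.
\end{lemma}

\begin{proof}
Since measure quantifiers preserve Borel sets, the hypothesis of Lemma \ref{lemma-bound} is $\Pi^1_1$ in a code for $u$ and its conclusion is $\Sigma^1_2$ in that code. By Shoenfield absoluteness, it is enough to prove the lemma in a forcing extension satisfying $\mathsf{MA}_{\aleph_1}$. In such an extension, all $\mathbf{\Sigma^1_2}$ sets are measurable and have the Baire property \cite{ms}.

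Thus Lemma \ref{lemma-ideal} applies to the ideal of small sets. The relation $x \in X_r$ is Borel, so the cone theorem applies to each $X_r$, and both uses of Fubini's theorem concern Borel sets. It remains to prove Lemma \ref{lemma-cones} for this family. The relation ``$X_r$ contains the cone above $z$'' is $\mathbf{\Pi^1_1}$, so by Kond\^o's theorem it is uniformized by a function with a $\mathbf{\Pi^1_1}$ graph. This function is measurable, and we can finish by Lusin's theorem as before.
\end{proof}

\begin{theorem}[$\ZFC$]
Theorems \ref{thm-compare}, \ref{thm-gap} and \ref{thm-singleton} hold for Borel functions.
\end{theorem}

\begin{proof}
When the given functions are Borel, so are all the rates and all the maps $u$ in the proofs. The cone theorem is applied only to Borel sets, since the Turing saturation of a Borel set is Borel. The only remaining point is the choice of a $\Pi^0_2$ definition of $f(x)$. The statement that the $e^{\text{th}}$ formula has $f(x)$ as its unique solution is $\mathbf{\Pi^1_1}$ in $x$ and $e$. By number uniformization for $\mathbf{\Pi^1_1}$ relations \cite{kechris}, we can choose such an $e$ as a Borel function of $x$ on the relevant cone. So Lemma \ref{lemma-pointed} is applied only to Borel partitions.
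\end{proof}

We finish by showing that for Borel functions, the prewellordering predicted by Martin's conjecture exists once growth is measured arithmetically.

\begin{corollary}[$\ZFC$]
Let $f$ be Borel, Turing invariant and above the identity. There is a countable limit ordinal $\lambda(f)$ such that the following hold on a cone.
\begin{enumerate}
    \item A real is arithmetic in $f(x)$ if and only if it is computable from $f(x) \oplus x^{(\beta)}$ for some $\beta < \lambda(f)$.
    \item Every function arithmetic in $f(x)$ is dominated by a function computable from $x^{(\beta)}$ for some $\beta < \lambda(f)$.
\end{enumerate}
Consequently, such functions are prewellordered by the relation ``on a cone, every function arithmetic in $f(x)$ is dominated by one arithmetic in $g(x)$.''
\end{corollary}

\begin{proof}
Let $\alpha_n$ be the level of $x \mapsto f(x)^{(n)}$. By the proof of Theorem \ref{thm-gap}, there is a cone on which, for all $n$,
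\[
f(x)^{(n+1)} \le_T f(x)^{(n)} \oplus x^{(\alpha_n)} \qquad\text{and}\qquad x^{(\alpha_n + 1)} \le_T f(x)^{(n+2)}.
\]
The $\alpha_n$ are nondecreasing, and the second inequality implies that $\alpha_{n+2} > \alpha_n$. So $\lambda(f) = \sup_n \alpha_n$ is a limit ordinal. The two inequalities give (1) by induction on $n$, and (2) follows from the definition of level.

If $\lambda(f) \le \lambda(g)$, then (1) and (2) show that on a cone, every function arithmetic in $f(x)$ is dominated by one arithmetic in $g(x)$. If $\lambda(f) > \lambda(g)$, then on a cone the busy beaver function of $x^{(\lambda(g))}$ is arithmetic in $f(x)$ and is not dominated by any function arithmetic in $g(x)$. So the relation holds exactly when $\lambda(f) \le \lambda(g)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bj} T.~Bartoszy\'nski and H.~Judah, \emph{Set Theory: On the Structure of the Real Line}, A K Peters, 1995.

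\bibitem{ds} R.~G.~Downey and R.~A.~Shore, \emph{There is no degree invariant half-jump}, Proc. Amer. Math. Soc. \textbf{125} (1997), 3033--3037.

\bibitem{fz} I.~Farah and J.~Zapletal, \emph{Between Maharam's and von Neumann's problems}, Math. Res. Lett. \textbf{11} (2004), 673--684.

\bibitem{hk} G.~Hjorth and A.~S.~Kechris, \emph{Rigidity theorems for actions of product groups and countable Borel equivalence relations}, Mem. Amer. Math. Soc. \textbf{177} (2005), no.~833.

\bibitem{js} V.~F.~R.~Jones and K.~Schmidt, \emph{Asymptotically invariant sequences and approximate finiteness}, Amer. J. Math. \textbf{109} (1987), 91--114.

\bibitem{kechris} A.~S.~Kechris, \emph{Classical Descriptive Set Theory}, Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem{lutz} P.~Lutz, \emph{Martin's conjecture for regressive functions on the hyperarithmetic degrees}, arXiv:2306.05746, 2023.

\bibitem{ls} P.~Lutz and B.~Siskind, \emph{Part 1 of Martin's Conjecture for order-preserving and measure-preserving functions}, J. Amer. Math. Soc. \textbf{38} (2025), 319--367.

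\bibitem{mss} A.~Marks, T.~A.~Slaman and J.~R.~Steel, \emph{Martin's conjecture, arithmetic equivalence, and countable Borel equivalence relations}, in The Cabal Seminar, Volume III, Lecture Notes in Logic 43, 2016. arXiv:1109.1875.

\bibitem{martin66} D.~A.~Martin, \emph{Classes of recursively enumerable sets and degrees of unsolvability}, Z. Math. Logik Grundlagen Math. \textbf{12} (1966), 295--310.

\bibitem{martin68} D.~A.~Martin, \emph{The axiom of determinateness and reduction principles in the analytical hierarchy}, Bull. Amer. Math. Soc. \textbf{74} (1968), 687--689.

\bibitem{ms} D.~A.~Martin and R.~M.~Solovay, \emph{Internal Cohen extensions}, Ann. Math. Logic \textbf{2} (1970), 143--178.

\bibitem{sacks} G.~E.~Sacks, \emph{Higher Recursion Theory}, Springer, 1990.

\bibitem{shelah} S.~Shelah, \emph{How special are Cohen and random forcings, i.e.\ Boolean algebras of the family of subsets of reals modulo meagre or null}, Israel J. Math. \textbf{88} (1994), 159--174.

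\bibitem{ss} T.~A.~Slaman and J.~R.~Steel, \emph{Definable functions on degrees}, in Cabal Seminar 81--85, Lecture Notes in Mathematics 1333, Springer, 1988, 37--55.

\bibitem{steel} J.~R.~Steel, \emph{A classification of jump operators}, J. Symbolic Logic \textbf{47} (1982), 347--358.

\bibitem{steifer} T.~Steifer, \emph{On the nonuniversality of Turing equivalence}, arXiv:2612.13960, 2026.

\bibitem{thomas} S.~Thomas, \emph{Martin's conjecture and strong ergodicity}, Arch. Math. Logic \textbf{48} (2009), 749--759.

\end{thebibliography}

\end{document}
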